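\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Scal}{\mathrm{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\Nash}{\mathcal{N}}

\title{\textsc{The spinorial energy and singularities of Ricci flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that the spinorial energy, and hence the ADM mass, controls the singularities of asymptotically Euclidean Ricci flows with nonnegative scalar curvature. In every dimension, the energy bounds the capacity of the region of high curvature. A flow which outlives a time determined by the energy is immortal, and converges to Euclidean space at an optimal, universal rate. No spin or noncollapsing hypothesis is made. The heat kernel method behind these estimates also gives an explicit criterion for finite-time singularities of general Ricci flows.
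\end{abstract}

\section{Introduction}

A dissipated energy need not prevent a solution of a parabolic equation from breaking down, but it can restrict when and where this happens. Leray \cite{Le} showed that a viscous fluid can become singular only before a time determined by its initial energy. In general relativity, Penrose \cite{Pe} showed that a trapped surface forces a singularity, and the mass bounds the size of the horizon \cite{Br}. This paper proves statements of these kinds for the Ricci flow $\partial_tg=-2\Ric$, in all dimensions $n\geq3$.

Let $(M^n,g)$ be an asymptotically Euclidean (AE) manifold with nonnegative, integrable scalar curvature and ADM mass $\mass$. There is a unique function $f$, decaying at infinity, for which Perelman's weighted scalar curvature
\begin{equation}
\Scal_f=\Scal+2\Delta f-|\nabla f|^2
\end{equation}
vanishes. Define the \emph{energy} of $g$ by
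\begin{equation}\label{eqn: kappa}
\kappa(g)=\frac14\Big(\mass-\int_M\Scal\,e^{-f/2}dV\Big).
\end{equation}
It satisfies $0\leq4\kappa\leq\mass$, and goes back to Haslhofer \cite{Has} and Deruelle--Ozuch \cite{DO}. On spin manifolds, Baldauf and Ozuch \cite{BO1,BO2} identified $\kappa$ with the weighted Dirichlet energy of a weighted Witten spinor, and proved that along the Ricci flow
\begin{equation}\label{eqn: dissipation}
\frac{d}{dt}\kappa=-\frac12\int_M|\Ric+\Hess_f|^2\,e^{-f}dV.
\end{equation}

Formula (\ref{eqn: dissipation}) raises the question of how much of the flow the energy controls. Like the energy of a fluid, $\kappa$ is supercritical: it scales as length to the power $n-2$. In addition, it gives no control of the Sobolev constant or of Perelman's entropy. A manifold of arbitrarily small mass may hide a large, collapsed or topologically complicated region behind a thin neck.

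Let $(g(t))_{t\in[0,T)}$ be the maximal Ricci flow starting at $g$. The first theorem confines its singularities in space. Here $\mathrm{cap}(S)$ is the infimum of $\int|\nabla\phi|^2dV$ over Lipschitz functions $\phi$ which vanish on $S$ and equal $1$ near infinity.

\begin{theorem}[Capacity of the singular region]\label{thm: capacity}
For each $\delta>0$ there is a constant $C=C(n,\delta)$ with the following property. Along every AE Ricci flow with nonnegative, integrable scalar curvature, the set $S_t=\{|\Rm_{g(t)}|>\delta/t\}$ satisfies
\begin{equation}\label{eqn: capacity}
\mathrm{cap}_{g(t)}(S_t)\leq C\kappa(g)\qquad\text{for all }t\in(0,T).
\end{equation}
Moreover, $S_t$ is separated from infinity by a closed hypersurface of $g(t)$-area at most $C\mass^{\frac{n-1}{n-2}}$.
\end{theorem}

These are parabolic analogues of the mass-capacity and Penrose inequalities \cite{Br}, with the region of high curvature in place of the black hole. The main theorem confines the singularities in time.

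\begin{theorem}[Singular time]\label{thm: time}
There is a constant $C=C(n)$ such that every AE Ricci flow with nonnegative, integrable scalar curvature and initial energy $\kappa$ satisfies
\begin{equation}\label{eqn: dichotomy}
T\leq C\kappa^{\frac{2}{n-2}}\qquad\text{or}\qquad T=\infty.
\end{equation}
If $T=\infty$, then $g(t)$ converges smoothly to a metric $g_\infty$ for which $(M,g_\infty)$ is isometric to $\R^n$, and for all $t>C\kappa^{\frac2{n-2}}$,
\begin{equation}\label{eqn: decay}
|g(t)-g_\infty|_{g_\infty}+t\,|\Rm|\leq C\sqrt\kappa\;t^{-\frac{n-2}{4}},\qquad \Scal\leq C\mass\,t^{-\frac n2}.
\end{equation}
\end{theorem}

In particular, if $M$ is not diffeomorphic to $\R^n$, then the flow becomes singular no later than $C\mass^{2/(n-2)}$. Restarting the flow gives the analogue of Leray's lower bound: $\kappa(g(t))\geq c(n)(T-t)^{(n-2)/2}$ whenever $T<\infty$. The curvature bounds in (\ref{eqn: decay}) are optimal up to the constant; see Remark \ref{rem: optimal}.

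The closest earlier result is due to Li \cite{Li}, who proved that an AE Ricci flow with nonnegative scalar curvature converges to $\R^n$ \emph{if} it is immortal, with estimates depending on the initial metric. Immortality was known in special cases, such as rotationally symmetric data without minimal spheres \cite{OW}, and data whose $L^{n/2}$ curvature is small relative to the Sobolev constant \cite{Ch}. In Theorem \ref{thm: time}, immortality is a conclusion, and the initial metric enters only through $\kappa$ and $\mass$.

This uniformity gives a bi-Lipschitz stability theorem for the positive mass theorem. For stability under other curvature hypotheses, see \cite{BF,BX,DS2}.

\begin{corollary}[Bi-Lipschitz stability]\label{cor: stability}
If an AE manifold has nonnegative, integrable scalar curvature, $|\Rm|\leq1$ and $\kappa\leq c(n)$, then it admits a diffeomorphism to $\R^n$ with bi-Lipschitz constant at most $1+C(n)\kappa^{2/(n+2)}$.
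\end{corollary}

The proofs have a static and a parabolic part. The static part produces almost Euclidean coordinates outside a set of capacity $C\kappa$. It adapts the minimal graph argument by which Wang and Zhang \cite{WZ} extended the stability theorem of Dong and Song \cite{DS1} to all dimensions, and it relies on the positive mass theorem \cite{SY1,W,BW}. Nothing is known about the exceptional set, so Perelman's pseudolocality theorem \cite{P} does not apply. The parabolic part, which is the new step, is a pseudolocality argument that tolerates such a set. By the Poincar\'e inequality of Hein and Naber \cite{HN}, a conjugate heat measure of bounded density cannot straddle a cut of small capacity. If it lies on the Euclidean side, then its entropy is almost zero, and Bamler's estimates \cite{B1} in turn bound its density. These two facts propagate each other inward from infinity.

The principle that heat measures cannot straddle a neck applies to all Ricci flows. It yields a singularity theorem whose hypotheses resemble those of Penrose: a lower curvature bound, a separating region of focusing, and noncompactness. For $\sigma,\ell>0$, let
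\begin{equation}
t_*=\frac{4n}{\sigma}+\frac{64\pi n^2}{\sigma^2\ell^2}.
\end{equation}

\begin{theorem}[Singularity theorem]\label{thm: band}
Let $(M^n,g)$ be complete and connected, with bounded curvature. Let $M_-$ and $M_+$ be closed subsets at distance $\ell>0$, each containing balls of arbitrarily large radius. Suppose that $\Lambda\geq0$, $\sigma>0$, and that for some smooth function $f$ with bounded gradient and Laplacian,
\begin{equation}
\Scal_f\geq-\Lambda\ \text{ on }M,\qquad \Scal_f\geq\sigma\ \text{ on }M\setminus(M_-\cup M_+).
\end{equation}
Then every $t\in(0,T)$ satisfies
\begin{equation}\label{eqn: band}
\sigma\leq\Big(\frac n{2t}+\Lambda\Big)\Big(1+\frac{2\sqrt{\pi t}}{\ell}\Big).
\end{equation}
In particular, $T\leq t_*$ if $2\Lambda t_*\leq n$.
\end{theorem}

On the round cylinder, (\ref{eqn: band}) gives $T\leq n/2\sigma$, while the true value is $(n-1)/2\sigma$. By passing to a cover, the theorem applies to nonseparating necks in closed manifolds. Its proof also applies to dumbbells.

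\begin{corollary}[Dumbbells]\label{cor: dumbbell}
Let $(M^n,g)$ be closed and connected, with $\Scal\geq-1$. Let $M_\pm$ be closed subsets at distance $\ell>0$, with $\Scal\geq\sigma>0$ outside $M_-\cup M_+$. Suppose each of $M_\pm$ contains a unit ball on which $|\Rm|\leq1$ and whose center has injectivity radius at least $1$. If $t_*\leq c(n)$, then $T\leq t_*$.
\end{corollary}

\begin{corollary}[Splitting]\label{cor: splitting}
Let a complete, connected, immortal Ricci flow have nonnegative scalar curvature, and bounded curvature on compact time intervals. If it has at least two ends, then it is a static product $N\times\R$ with $N$ closed and Ricci-flat.
\end{corollary}

Singularities caused by necks were predicted by Hamilton, who gave an argument by minimal spheres in dimension three \cite{Ha}. In higher dimensions they have been constructed under symmetry assumptions \cite{Si,AK,IKS}. Corollary \ref{cor: dumbbell} assumes nothing about the shape or topology of the neck. Unlike those works, it does not describe the singularity. All results here concern the smooth flow up to its first singular time, and the constants are not claimed to be sharp.

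Section \ref{sec: background} collects background on heat kernels and on the energy. Section \ref{sec: cutoffs} proves the static estimate and the entropy estimate. Section \ref{sec: singularities} combines them to prove the results above. Appendix \ref{sec: appendix} extends two Euclidean inequalities to immersed domains.

\section{Heat kernels and energy on evolving manifolds}\label{sec: background}

\subsection{Conjugate heat measures.}

All Ricci flows are complete and connected, with bounded curvature on compact time intervals. If the maximal time $T$ is finite, then the curvature is unbounded as $t\to T$ \cite{Sh}. Let $K(x,t;y,s)$ be the heat kernel of the flow. For $t>0$, write $K=K(x,t;\cdot,0)$, and define a probability measure, the heat operator, and the Nash entropy by
\begin{equation}
d\nu_{x,t}=K\,dV_{g(0)},\qquad P_t\phi(x)=\int\phi\,d\nu_{x,t},\qquad
\Nash(x,t)=-\int\log K\,d\nu_{x,t}-\frac n2\log(4\pi et).
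\end{equation}
Gradients and curvatures inside an integral against $\nu=\nu_{x,t}$ are those of $g(0)$.

The following facts are due to Perelman \cite{P}, Hein--Naber \cite{HN} and Bamler \cite[\S\S5--7, 10, 11]{B1}. For their extension from closed flows to the present setting, see \cite[Appendix]{B2} and \cite{CMZ}. First,
\begin{equation}\label{eqn: Fisher}
\int\big(|\nabla\log K|^2+\Scal\big)\,d\nu\leq\frac n{2t},
\end{equation}
and every bounded Lipschitz function $\phi$ satisfies
\begin{equation}\label{eqn: Poincare}
\int|\phi-P_t\phi(x)|\,d\nu\leq\sqrt{\pi t}\int|\nabla\phi|\,d\nu,\qquad
\int|\phi-P_t\phi(x)|^2d\nu\leq2t\int|\nabla\phi|^2d\nu.
\end{equation}
If $\Scal\geq0$, then for some $C_0=C_0(n)\geq1$,
\begin{equation}\label{eqn: kernel}
K\leq C_0\,t^{-n/2}e^{-\Nash(x,t)},\qquad|\nabla\Nash(\cdot,t)|^2_{g(t)}\leq\frac n{2t}.
\end{equation}
Finally, for each $\delta>0$ there is $\eta=\eta(n,\delta)\in(0,\frac12]$ such that
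\begin{equation}\label{eqn: regularity}
\Nash(x,t)\geq-2\eta\quad\Longrightarrow\quad|\Rm|(x,t)\leq\frac\delta t\quad\text{and}\quad\mathrm{inj}_{g(t)}(x)\geq c(n)\sqrt t.
\end{equation}

Some more elementary facts are also needed. The Bochner formula and the equation $\partial_t\,dV=-\Scal\,dV$ give
\begin{equation}\label{eqn: contraction}
|\nabla P_t\phi|^2_{g(t)}\leq P_t|\nabla\phi|^2,\qquad
\int P_t\phi\,dV_{g(t)}\leq\int\phi\,dV_{g(0)}\quad\text{if }\phi\geq0\text{ and }\Scal\geq0.
\end{equation}
If $|\Rm|\leq A/t$ on $[0,t]$, then Laplacian comparison for $(t+d_{g(s)}(x,\cdot)^2)^{1/2}$ gives
\begin{equation}\label{eqn: tight}
\nu_{x,t}\big(M\setminus B_{g(0)}(x,\rho\sqrt t)\big)\leq C(n,A)/\rho.
\end{equation}
On an AE flow, $K(\cdot,t;\cdot,0)$ is bounded for each fixed $t$, by a constant depending on the flow \cite{CTY}.

\subsection{The energy.}

A complete, connected, oriented manifold is AE if the complement of a compact set consists of finitely many ends, each with coordinates in the exterior of a ball in which $\partial^k(g_{ij}-\delta_{ij})=O(r^{-\tau-k})$ for all $k$. Here $\tau>\frac{n-2}2$, and one may assume $\tau<n-2$. Several ends are allowed in all results of this paper. One end is distinguished, and the mass, the energy and the word ``infinity'' refer to it. The mass is normalized by
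\begin{equation}
\mass(g)=\lim_{\rho\to\infty}\int_{r=\rho}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{r}\,dA.
\end{equation}
From now on, AE manifolds are assumed to have nonnegative, integrable scalar curvature. These conditions and the mass are preserved by the Ricci flow \cite{DM,Li}. The positive mass theorem states that the mass of each end is nonnegative, and vanishes only on $\R^n$ \cite{SY1,W,BW}. For nonnegativity, decay in $C^{2,\alpha}$ suffices; see \cite[Thm.\ 2.1]{WZ}.

The equation $\Scal_f=0$ says that $v=e^{-f/2}$ solves $4\Delta v=\Scal v$. There is a unique solution tending to $1$ in every end, and $0<v\leq1$. Thus $f\geq0$, and $\partial^kf=O(r^{-\tau-k})$. Following \cite{LLS}, consider the conformal metric
\begin{equation}\label{eqn: conformal}
\tilde g=e^{-\frac{2f}{n-1}}g,\qquad\Scal_{\tilde g}=\frac{|\nabla f|^2_{\tilde g}}{n-1},\qquad
\mass(\tilde g)=\mass(g)-4\lim_{\rho\to\infty}\int_{r=\rho}\partial_rv\,dA.
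\end{equation}
Define $\kappa(g)=\frac14\mass(\tilde g)$. When $M$ has one end, this agrees with (\ref{eqn: kappa}) by the divergence theorem. The flux in (\ref{eqn: conformal}) is nonnegative because $v\leq1$, so $0\leq4\kappa\leq\mass$. If $\kappa=0$, then $\tilde g$ is Euclidean, $f=0$, and the results are trivial. Hence $\kappa>0$ is assumed below.

\section{Almost Euclidean cutoffs}\label{sec: cutoffs}

This section proves the two estimates behind Theorems \ref{thm: capacity} and \ref{thm: time}. A Lipschitz function $\zeta:M\to[0,1]$ is called an \emph{$\epsilon$-cutoff} for $g$ if a neighborhood of its support admits a local diffeomorphism $U$ to $\R^n$ with
\begin{equation}
e^{-2\epsilon}g\leq U^*g_\euc\leq e^{2\epsilon}g.
\end{equation}
The map $U$ need not be injective. Write $E(\zeta)=\int|\nabla\zeta|^2dV$. If $\epsilon\leq1$ and $\zeta(1-\zeta)$ has compact support, then the Sobolev inequality of Lemma \ref{lem: immersed}, applied to $\zeta(1-\zeta)$, gives
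\begin{equation}\label{eqn: transition}
\mathrm{vol}\{\tfrac18\leq\zeta\leq\tfrac78\}\leq C(n)\,E(\zeta)^{\frac n{n-2}}.
\end{equation}

The first estimate says that the energy bounds the capacity of the non-Euclidean part of the manifold. Step 2 of its proof is the argument of Wang and Zhang \cite{WZ}.

\begin{proposition}[Existence of cutoffs]\label{prop: cutoff}
For every $\epsilon\in(0,1]$, an AE manifold admits an $\epsilon$-cutoff $\zeta$ with
\begin{equation}
E(\zeta)\leq C(n,\epsilon)\,\kappa(g).
\end{equation}
Outside a compact set, $\zeta=1$ in the distinguished end and $\zeta=0$ in the other ends. Moreover, $f\leq1$ on the support of $\zeta$.
\end{proposition}

\begin{proof}
Let $\theta>0$ be a small dimensional multiple of $\epsilon$, and let $a=\frac{4(n-1)}{n-2}$.

\emph{Step 1: Approximation.} There is an AE metric $h$, harmonically flat in the distinguished end, such that
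\begin{equation}\label{eqn: h}
e^{-\theta}\tilde g\leq h\leq e^\theta\tilde g,\qquad m:=\mass(h)\leq5\kappa,\qquad\Scal_h\geq\tfrac12\Scal_{\tilde g}\ \text{ on }\{f\geq\theta\}.
\end{equation}
This is the density theorem of Schoen and Yau \cite{SY2}; see also \cite[\S10]{LP}. One sets $h_0=\chi\tilde g+(1-\chi)g_\euc$, where $\chi$ cuts off far out in the distinguished end, solves $a\Delta_{h_0}\varphi=(\Scal_{h_0}-\chi\Scal_{\tilde g})\varphi$, and takes $h=\varphi^{4/(n-2)}h_0$. Then $\Scal_h=\varphi^{-4/(n-2)}\chi\Scal_{\tilde g}$. As the cutoff moves outward, $\varphi\to1$ uniformly and $\mass(h)\to\mass(\tilde g)$. Since $\{f\geq\theta\}$ is compact, (\ref{eqn: h}) follows. Norms below are those of $h$, unless indicated otherwise.

\emph{Step 2: Minimal graphs.} By \cite[Thm.\ 3.1 and Lem.\ 3.3]{WZ}, there is $p=p(n)\in(0,1]$ such that, for $j=1,\dots,n$, the equation
\begin{equation}
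\Div\Big(\frac{\nabla u_j}{W_j}\Big)=0,\qquad W_j=\sqrt{1+|\nabla u_j|^2},
\end{equation}
has a smooth solution on $M$ with the following asymptotics in weighted $C^{3,\alpha}$. In the distinguished end,
\begin{equation}\label{eqn: asymptotics}
u_j=p\,x^j+q_j+O(r^{\frac94-n}),\qquad|\partial^kq_j|\leq C(n,k)\,m\,r^{3-n-k},
\end{equation}
and in the other ends $u_j=O(r^{2-n})$.

Let $\hat h=h+du_j\otimes du_j$ be the graph metric, $A_j=W_j^{-1}\nabla^2u_j$ the second fundamental form of the graph, and $\psi=\log W_j$. The Gauss equation and the Jacobi equation for $W_j^{-1}$ give the Schoen--Yau identity
\begin{equation*}
\Scal_{\hat h}=\Scal_h+|A_j|^2_{\hat h}+2|\nabla\psi|^2_{\hat h}-2\Delta_{\hat h}\psi.
\end{equation*}
Hence $h'=e^{-2\psi/(n-1)}\hat h$ has the nonnegative, integrable scalar curvature
\begin{equation}\label{eqn: graph curvature}
\Scal_{h'}=e^{\frac{2\psi}{n-1}}\Big(\Scal_h+|A_j|^2_{\hat h}+\frac n{n-1}|\nabla\psi|^2_{\hat h}\Big).
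\end{equation}
By (\ref{eqn: asymptotics}), $h'$ is asymptotically Euclidean in $C^{2,\alpha}$ after a linear change of coordinates depending only on $n$ and $j$, and $|\partial h'|\leq C(n)\,m\,r^{1-n}+o(r^{1-n})$. Therefore $\mass(h')\leq C(n)m$.

Let $w_j$ solve $a\Delta_{h'}w_j=\Scal_{h'}w_j$, with limit $1$ in the distinguished end and $0$ in the others. Then $0<w_j\leq1$. Let $w_j^\circ\geq0$ be the solution with the limits $0$ and $1$ exchanged. For $s>0$, the metric $(w_j+sw_j^\circ)^{4/(n-2)}h'$ is complete, asymptotically Euclidean and scalar-flat, so its mass is nonnegative. Letting $s\to0$ and integrating by parts gives
\begin{equation}
\int_M\big(a|\nabla w_j|^2_{h'}+\Scal_{h'}w_j^2\big)dV_{h'}\leq\mass(h').
\end{equation}
Where $|\nabla u_j|\leq2$, the metrics $h$, $\hat h$ and $h'$ are uniformly equivalent. By (\ref{eqn: graph curvature}),
\begin{equation}\label{eqn: Hessian}
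\int_{\{|\nabla u_j|\leq2\}}\Big(|\nabla w_j|^2+w_j^2\big(\Scal_h+|\nabla^2u_j|^2\big)\Big)dV_h\leq C(n)\kappa.
\end{equation}

\emph{Step 3: The cutoff.} Let $U=p^{-1}(u_1,\dots,u_n)$ and $G_{jk}=\langle\nabla U_j,\nabla U_k\rangle$, and define
\begin{equation}
Q=|G-\mathrm{Id}|+(f-\theta)_++\sum_j(1-w_j).
\end{equation}
Then $Q\to0$ in the distinguished end, and $\liminf Q\geq1$ in the others. On the open set $\{Q<2\theta\}$, one has $|\nabla u_j|\leq2$, $w_j\geq\frac12$ and $f\leq3\theta$, and the metrics $g$, $h$ and $U^*g_\euc$ agree up to a factor $1+C(n)\theta$. By (\ref{eqn: conformal}) and (\ref{eqn: h}), $|\nabla(f-\theta)_+|^2\leq C(n)\Scal_h$. Hence (\ref{eqn: Hessian}) implies
\begin{equation*}
\int_{\{Q<2\theta\}}|\nabla Q|^2_g\,dV_g\leq C(n)\kappa.
\end{equation*}
The function $\zeta=\min\{1,(2-2Q/\theta)_+\}$ has the required properties.
\end{proof}

The second estimate says that a heat measure of bounded density which sees the cutoff, but not its gradient, has almost Euclidean entropy. Only the sign of the scalar curvature is used outside the support of the cutoff.

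\begin{proposition}[Entropy estimate]\label{prop: entropy}
For $\eta>0$ and $A\geq1$ there is $\epsilon=\epsilon(n,\eta,A)>0$ with the following property. Consider a Ricci flow with $\Scal\geq0$, and an $\epsilon$-cutoff $\zeta$ for $g(0)$. If
\begin{equation}
K(x,t;\cdot,0)\leq A\,t^{-n/2},\qquad P_t\zeta(x)\geq\tfrac12,\qquad t\,P_t|\nabla\zeta|^2(x)\leq\epsilon,
\end{equation}
then $\Nash(x,t)\geq-\eta$.
\end{proposition}

\begin{proof}
Rescale so that $t=1$. Implicit constants depend only on $n$ and $A$. Let $\xi=\min\{1,4\zeta\}$ and $\varphi=\xi\sqrt K$. By (\ref{eqn: Poincare}) and Chebyshev's inequality,
\begin{equation}\label{eqn: outside}
\nu\{\xi<1\}=\nu\{\zeta<\tfrac14\}\leq32\epsilon.
\end{equation}
Since $\Scal\geq0$, (\ref{eqn: Fisher}) gives
\begin{equation*}
2\|\nabla\varphi\|_{L^2(dV)}\leq\|\nabla\log K\|_{L^2(\nu)}+2\|\nabla\xi\|_{L^2(\nu)}\leq\sqrt{n/2}+8\sqrt\epsilon.
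\end{equation*}
In the flat metric $\gamma=U^*g_\euc$, it follows that
\begin{equation*}
\int\varphi^2dV_\gamma=1+O(\epsilon),\qquad4\int|\nabla\varphi|^2_\gamma\,dV_\gamma\leq\frac n2+O(\sqrt\epsilon).
\end{equation*}
Apply the logarithmic Sobolev inequality of Lemma \ref{lem: immersed} to $\varphi$ times distance cutoffs exhausting $M$, and pass to the limit. This yields
\begin{equation}\label{eqn: intermediate}
\int\varphi^2\log\frac{\varphi^2}A\,dV_\gamma\leq-\frac n2\log(4\pi e)-\log A+O(\sqrt\epsilon).
\end{equation}
The integrand is nonpositive and $dV\geq e^{-n\epsilon}dV_\gamma$, so (\ref{eqn: intermediate}) also holds with $dV$ in place of $dV_\gamma$. Because $K\leq A$ and $-s\log s\leq1-s$,
\begin{equation*}
K\log\frac KA\leq\xi^2K\log\frac KA\leq\varphi^2\log\frac{\varphi^2}A+(1-\xi^2)K.
\end{equation*}
Integrating and using (\ref{eqn: outside}) gives $\int\log K\,d\nu\leq-\frac n2\log(4\pi e)+O(\sqrt\epsilon)$. This proves the proposition for small $\epsilon$.
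\end{proof}

\section{Singularities}\label{sec: singularities}

\subsection{The region of high curvature.}

Fix $\delta>0$, and let $\eta$ be given by (\ref{eqn: regularity}). Let $A=eC_0$, and let $\epsilon\leq10^{-3}$ be given by Proposition \ref{prop: entropy} for these $\eta$ and $A$. Let $\zeta$ be the $\epsilon$-cutoff for $g(0)$ from Proposition \ref{prop: cutoff}. For a fixed $t\in(0,T)$, consider the continuous functions
\begin{equation}
\Nash=\Nash(\cdot,t),\qquad Z=P_t\zeta,\qquad D=t\,P_t|\nabla\zeta|^2.
\end{equation}
By (\ref{eqn: kernel}), $K\leq At^{-n/2}$ when the base point lies in $\{\Nash\geq-1\}$. Proposition \ref{prop: entropy} therefore gives a gap in the values of the entropy:
\begin{equation}\label{eqn: gap}
\Nash\geq-1,\quad Z\geq\tfrac12,\quad D\leq\epsilon\qquad\Longrightarrow\qquad\Nash\geq-\eta.
\end{equation}

\begin{lemma}\label{lem: infinity}
Far out in the distinguished end, $Z\geq\frac34$ and $\Nash\geq-\eta$. In every other end, $Z\to0$.
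\end{lemma}

\begin{proof}
The statements about $Z$ follow from (\ref{eqn: tight}). Let $A'\geq1$ be a bound for $t^{n/2}K(\cdot,t;\cdot,0)$, which may depend on the flow, and let $\epsilon'=\epsilon(n,\eta,A')$. Let $\zeta'$ be a smooth cutoff supported far out in the distinguished end and equal to $1$ near infinity. The AE chart makes $\zeta'$ an $\epsilon'$-cutoff. By (\ref{eqn: tight}), $P_t\zeta'\to1$ and $P_t|\nabla\zeta'|^2\to0$ at infinity. Proposition \ref{prop: entropy}, applied to $\zeta'$, gives the claim about $\Nash$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: capacity}]
Let $\chi(s)=\min\{1,s_+\}$, and define
\begin{equation}
\phi=\chi(4Z-2)\,\chi(2+\Nash/\eta).
\end{equation}
By Lemma \ref{lem: infinity}, $\phi=1$ near infinity. By (\ref{eqn: regularity}), $\phi=0$ on $S_t$. The gradient of the second factor contributes to $\nabla\phi$ only where $Z>\frac12$ and $-2\eta<\Nash<-\eta$. There $D>\epsilon$, by (\ref{eqn: gap}). Hence (\ref{eqn: kernel}) and (\ref{eqn: contraction}) give, almost everywhere,
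\begin{equation}
|\nabla\phi|^2_{g(t)}\leq32\,\frac Dt+\frac n{\eta^2t}\mathbf 1_{\{D>\epsilon\}}\leq\Big(32+\frac n{\eta^2\epsilon}\Big)P_t|\nabla\zeta|^2.
\end{equation}
By (\ref{eqn: contraction}), the integral of the right side against $dV_{g(t)}$ is at most $CE(\zeta)\leq C\kappa$. This proves (\ref{eqn: capacity}).

For the area bound, work in the metric $g(t)$. Proposition \ref{prop: cutoff} gives a $1$-cutoff $\zeta_t$ with $E(\zeta_t)\leq C\kappa(g(t))\leq C\mass$. Then $\xi=\phi\zeta_t$ is a $1$-cutoff which vanishes on $S_t$, and $E(\xi)\leq C\mass$. Outside a compact set, it equals $1$ in the distinguished end and $0$ in the others. By (\ref{eqn: transition}) and the Cauchy--Schwarz inequality,
\begin{equation*}
\int_{\{1/8\leq\xi\leq7/8\}}|\nabla\xi|\,dV\leq C\mass^{\frac12}\,\mass^{\frac n{2(n-2)}}=C\mass^{\frac{n-1}{n-2}}.
\end{equation*}
Approximate $\xi$ uniformly and in $H^1$ by a smooth function which agrees with it outside a compact set. By the coarea formula and Sard's theorem, some regular level between $\frac13$ and $\frac23$ is the required hypersurface.
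\end{proof}

At late times, the exceptional set in the preceding proof is empty.

\begin{proposition}\label{prop: late}
There is $C_1=C_1(n,\delta)$ such that, if $C_1\kappa^{2/(n-2)}\leq t<T$, then $\Nash\geq-\eta$ and $Z\geq\frac34$ on all of $M$. In particular, $M$ has one end.
\end{proposition}

\begin{proof}
The quantity $\beta=t^{-(n-2)/2}E(\zeta)$ is as small as desired when $C_1$ is large. Let $x$ be a point with $\Nash(x)>-1$ and $Z(x)>\frac12$. Then $K\leq At^{-n/2}$, so by (\ref{eqn: transition}),
\begin{equation}\label{eqn: small}
D(x)\leq A\beta\leq\epsilon,\qquad\nu_{x,t}\{\tfrac18\leq\zeta\leq\tfrac78\}\leq CA\beta^{\frac n{n-2}}<\tfrac12.
\end{equation}
The first inequality and (\ref{eqn: gap}) give $\Nash(x)\geq-\eta$. By (\ref{eqn: Poincare}), it also gives
\begin{equation*}
\nu_{x,t}\{|\zeta-Z(x)|>\tfrac18\}\leq128\epsilon<\tfrac12.
\end{equation*}
If $Z(x)\leq\frac34$, this contradicts the second inequality in (\ref{eqn: small}). Consequently,
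\begin{equation}
\{\Nash>-1,\ Z>\tfrac12\}=\{\Nash\geq-\eta,\ Z\geq\tfrac34\}.
\end{equation}
This set is open and closed, and it is nonempty by Lemma \ref{lem: infinity}. Hence it is all of $M$. Since $Z\to0$ in any other end, there is no other end.
\end{proof}

\subsection{Long-time behavior.}

\begin{proof}[Proof of Theorem \ref{thm: time}]
Take $\delta=\frac1{8n}$ and $t_0=C_1\kappa^{2/(n-2)}$, and suppose that $T>t_0$. Below, $C$ and $c$ depend only on $n$.

\emph{Step 1: Immortality.} By Proposition \ref{prop: late} and (\ref{eqn: regularity}),
\begin{equation}\label{eqn: type III}
|\Rm|\leq\frac1{8nt}\quad\text{and}\quad\mathrm{inj}_{g(t)}\geq c\sqrt t\qquad\text{on }M\times[t_0,T).
\end{equation}
Thus $T=\infty$, which proves (\ref{eqn: dichotomy}). By Shi's estimates \cite{Sh}, the flow has bounded geometry of every order at scale $\sqrt t$ for $t\geq2t_0$.

By (\ref{eqn: type III}), $g(t)\leq(t/t_0)^{1/4}g(t_0)$. For large $t$, any given compact set therefore lies in a ball of radius less than the injectivity radius. Hence $M$ is contractible, and in particular spin. The monotonicity formula (\ref{eqn: dissipation}) of \cite{BO2} now applies. With $\Ric_f=\Ric+\Hess_f$, it gives
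\begin{equation}\label{eqn: total}
\kappa(g(t))\leq\kappa,\qquad\int_0^\infty\!\!\int_M|\Ric_f|^2\,e^{-f}dV\,dt\leq2\kappa.
\end{equation}

\emph{Step 2: The weight is bounded.} Let $s\geq2t_0$. If $\kappa(g(s))=0$, then $f=0$ at time $s$. Otherwise, restart the flow at time $s$, and apply Proposition \ref{prop: late} after a further time $s$. This is allowed because $\kappa(g(s))\leq\kappa$. It shows that the cutoff $\zeta_s$ of $g(s)$ satisfies
\begin{equation*}
\int_M\zeta_s\,K(x,2s;\cdot,s)\,dV_{g(s)}\geq\tfrac34\qquad\text{for all }x\in M.
\end{equation*}
By (\ref{eqn: tight}) and (\ref{eqn: type III}), every ball of radius $C\sqrt s$ then meets the support of $\zeta_s$, where $f\leq1$. The positive function $e^{-f/2}$ solves $4\Delta v=\Scal v$ on a manifold of bounded geometry at scale $\sqrt s$. Harnack's inequality gives
\begin{equation}\label{eqn: f bounded}
0\leq f\leq C\qquad\text{on }M\times[2t_0,\infty).
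\end{equation}

\emph{Step 3: Removing the weight.} The equation $\Scal_f=0$ implies $\mathrm{tr}\,\Ric_f=-\Delta_ff$ and, by the weighted Bianchi identity, $\Div_f\Ric_f=0$. Here $\Delta_f$ and $\Div_f$ are the Laplacian and divergence of the measure $d\mu=e^{-f}dV$. The weighted Bochner formula and integration by parts give
\begin{align*}
\int|\Hess_f|^2d\mu&=\int\big((\Delta_ff)^2-\Ric_f(\nabla f,\nabla f)\big)d\mu\\
&=\int\big((\mathrm{tr}\,\Ric_f)^2+f\langle\Ric_f,\Hess_f\rangle\big)d\mu.
\end{align*}
The boundary integrands are $O(r^{-2\tau-3})$, so they do not contribute. By (\ref{eqn: f bounded}), $\int|\Hess_f|^2d\mu\leq C\int|\Ric_f|^2d\mu$ for $t\geq2t_0$. Combined with (\ref{eqn: total}), this yields
\begin{equation}\label{eqn: Ricci L2}
\int_{2t_0}^\infty\!\int_M|\Ric|^2\,dV\,dt\leq C\kappa.
\end{equation}

\emph{Step 4: Decay.} The Ricci tensor solves the Lichnerowicz heat equation, which is linear with coefficients controlled at scale $\sqrt t$. Interior estimates on the time interval $[t/2,t]$, together with (\ref{eqn: Ricci L2}), give
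\begin{equation}\label{eqn: Ricci decay}
|\nabla^k\Ric|\leq C(n,k)\sqrt\kappa\;t^{-\frac{n+2}4-\frac k2}\qquad\text{for }t\geq4t_0.
\end{equation}
These bounds are integrable in time, since $n\geq3$. Hence $g(t)$ converges uniformly and smoothly to a complete metric $g_\infty$, and $|g(t)-g_\infty|_{g_\infty}\leq C\sqrt\kappa\,t^{-(n-2)/4}$. The limit is flat by (\ref{eqn: type III}), and $M$ is simply connected, so $(M,g_\infty)$ is Euclidean space.

The first variation of curvature gives $\big|\partial_t|\Rm|\big|\leq C(|\nabla^2\Ric|+|\Rm||\Ric|)$. Integrating from $t$ to $\infty$, and using (\ref{eqn: type III}) and (\ref{eqn: Ricci decay}), gives $|\Rm|\leq C\sqrt\kappa\,t^{-(n+2)/4}$.

Finally, (\ref{eqn: kappa}), (\ref{eqn: f bounded}) and the constancy of the mass give $\int\Scal\,dV\leq C\mass$ for $t\geq2t_0$. Also, $(\partial_t-\Delta)\Scal=2|\Ric|^2\leq C\kappa\,t^{-(n+2)/2}$ for $t\geq4t_0$. The parabolic mean value inequality gives $\Scal\leq C(\mass+\kappa)t^{-n/2}$ for $t\geq8t_0$. Since $4\kappa\leq\mass$, this proves (\ref{eqn: decay}).
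\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: stability}]
By \cite{Sh}, the flow exists and satisfies $|\Rm|\leq2$ on a time interval whose length depends only on $n$. If $\kappa$ is small, this interval contains $t=\kappa^{2/(n+2)}$, and $t>C\kappa^{2/(n-2)}$. By Theorem \ref{thm: time}, $T=\infty$ and
\begin{equation*}
|g-g_\infty|\leq|g-g(t)|+|g(t)-g_\infty|\leq Ct+C\sqrt\kappa\;t^{-\frac{n-2}4}\leq C\kappa^{\frac2{n+2}}.\qedhere
\end{equation*}
\end{proof}

\begin{remark}\label{rem: optimal}
Let $\varphi$ be the Newtonian potential of a nonzero, nonnegative bump function on $\R^n$, and let $g=(1+s\varphi)^{4/(n-2)}g_\euc$ with $s>0$ small. Then $\mass$ is a fixed multiple of $s$. The two terms of (\ref{eqn: kappa}) agree to first order in $s$, so $\kappa=O(s^2)$. On the other hand, $\sup\Scal_{g(1)}\geq\sup P_1\Scal_g\geq cs$. After rescaling, these flows attain both curvature bounds in (\ref{eqn: decay}) up to a constant, for arbitrarily large values of $t/\kappa^{2/(n-2)}$.
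\end{remark}

\subsection{Necks in general Ricci flows.}

When a neck has positive scalar curvature, (\ref{eqn: Fisher}) bounds its heat measure directly, and no entropy estimate is needed. In this subsection, $f$ denotes the weight of Theorem \ref{thm: band}.

\begin{proof}[Proof of Theorem \ref{thm: band}]
Let $\zeta=\min\{1,d(\cdot,M_-)/\ell\}$ and $V=\{0<\zeta<1\}$. Then $\zeta=0$ on $M_-$, $\zeta=1$ on $M_+$, and $\Scal_f\geq\sigma$ on $V$. Fix $t\in(0,T)$. Since $M_\pm$ contain arbitrarily large balls, (\ref{eqn: tight}) shows that $P_t\zeta$ takes values on both sides of $\frac12$. As $M$ is connected, there is a point $x$ with $P_t\zeta(x)=\frac12$. Let $\nu=\nu_{x,t}$. The first inequality in (\ref{eqn: Poincare}) gives
\begin{equation}\label{eqn: lower}
\frac{1-\nu(V)}2\leq\int|\zeta-\tfrac12|\,d\nu\leq\frac{\sqrt{\pi t}}\ell\,\nu(V).
\end{equation}
On the other hand, integration by parts and (\ref{eqn: Fisher}) give
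\begin{equation}\label{eqn: upper}
\sigma\nu(V)-\Lambda\leq\int\Scal_f\,d\nu=\int\big(\Scal+|\nabla\log K|^2-|\nabla(f+\log K)|^2\big)d\nu\leq\frac n{2t}.
\end{equation}
Together, (\ref{eqn: lower}) and (\ref{eqn: upper}) prove (\ref{eqn: band}). If $2\Lambda t_*\leq n$, then at $t=t_*$ the right side of (\ref{eqn: band}) is at most
\begin{equation*}
\frac n{t_*}+\frac{2n\sqrt\pi}{\ell\sqrt{t_*}}\leq\frac\sigma4+\frac\sigma4<\sigma.
\end{equation*}
Hence $T\leq t_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: dumbbell}]
Suppose that $T>t_*$. The preceding proof used the large balls only to show that $P_t\zeta$ takes values on both sides of $\frac12$. It suffices to verify this at $t=t_*$, and then to repeat that proof with $f=0$ and $\Lambda=1$.

Let $x_\pm$ be the centers of the two unit balls. By pseudolocality \cite[Thm.\ 10.3]{P}, there is $\rho=\rho(n)\in(0,1)$ such that $|\Rm|\leq\rho^{-2}$ on $B_{g(0)}(x_\pm,\rho)\times[0,t_*]$, provided $t_*\leq\rho^2$. Let $\chi_\pm$ be radial cutoffs for $g(0)$, supported in $B_{g(0)}(x_\pm,\rho/2)$ and equal to $1$ near $x_\pm$. On their supports, Shi's local estimate gives $|\nabla\Ric|\leq C(n)s^{-1/2}$ at time $s$. This bounds the change of the connection, so $|\Delta_{g(s)}\chi_\pm|\leq C(n)$ for $s\leq t_*$. The maximum principle gives $P_{t_*}\chi_\pm(x_\pm)\geq1-C(n)t_*$, which exceeds $\frac12$ if $t_*$ is small. Since $\chi_+\leq\zeta\leq1-\chi_-$, the claim follows.
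\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: splitting}]
Suppose that $\Scal$ does not vanish identically. By the strong maximum principle, $\Scal>0$ everywhere at some time, which may be taken as the initial time. Choose a compact smooth domain whose complement has at least two unbounded components. Let $M_-$ be the closure of one of them, and let $M_+$ be the closure of the union of all other components. Theorem \ref{thm: band} applies with $f=0$ and $\Lambda=0$, and gives $T<\infty$, a contradiction.

Hence $\Scal\equiv0$, and the equation $\partial_t\Scal=\Delta\Scal+2|\Ric|^2$ shows that the flow is Ricci-flat. A complete manifold with two ends contains a line, so it splits as $N\times\R$ by the Cheeger--Gromoll theorem \cite{CG}. The factor $N$ is compact because the product has more than one end.
\end{proof}

\appendix
\section{Appendix}\label{sec: appendix}

\subsection{Euclidean inequalities on immersed domains.}

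The following lemma is the reason that the coordinates of Proposition \ref{prop: cutoff} need not be injective.

\begin{lemma}\label{lem: immersed}
Let $U:\Omega\to\R^n$ be a local diffeomorphism, and equip $\Omega$ with the metric $U^*g_\euc$. Every compactly supported Lipschitz function $\varphi$ on $\Omega$, with $b=\int\varphi^2dV>0$, satisfies
\begin{equation*}
\|\varphi\|_{L^{2n/(n-2)}}\leq C(n)\|\nabla\varphi\|_{L^2},\qquad
\int\varphi^2\log\varphi^2\,dV\leq4\int|\nabla\varphi|^2dV+b\log b-b\Big(n+\frac n2\log4\pi\Big).
\end{equation*}
\end{lemma}

\begin{proof}
On $\R^n$, these are the Sobolev inequality and the sharp logarithmic Sobolev inequality \cite{G}. Define
\begin{equation*}
\bar\varphi(y)=\Big(\sum_{U(x)=y}\varphi(x)^2\Big)^{1/2}.
\end{equation*}
Over a small neighborhood of any point, the support of $\varphi$ lies in finitely many sheets, on each of which $U$ is an isometry. Thus $\bar\varphi$ is Lipschitz and compactly supported, and $\int\bar\varphi^2=b$. With sums taken over a fiber of $U$,
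\begin{equation*}
|\nabla\bar\varphi|^2\leq\sum|\nabla\varphi|^2,\qquad
\sum|\varphi|^{\frac{2n}{n-2}}\leq\bar\varphi^{\frac{2n}{n-2}},\qquad
\sum\varphi^2\log\varphi^2\leq\bar\varphi^2\log\bar\varphi^2.
\end{equation*}
Hence the two inequalities for $\bar\varphi$ imply those for $\varphi$.
\end{proof}

\end{document}
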